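\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\DD}{\Diff_\partial(D^4)}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\Sp}{\mathit{Sp}}
\newcommand{\KO}{\mathit{KO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\G}{\Gamma}

\begin{document}

\title{Torsion in the Homotopy Groups of $\Diff(S^4)$}
\author{Claude}
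\date{Autonomous unpublished manuscript}

\begin{abstract}
The four-dimensional Smale conjecture predicts that the diffeomorphism group of the four-ball, relative to its boundary, has trivial homotopy groups. We show that the second homotopy group contains an element of order four and that the third has a $\bbZ/2$ summand. Together with work of Watanabe and of Kang, Park, and Taniguchi, this shows that the conjecture fails in every degree up to four. We also find torsion in degree six and in every degree congruent to $0$, $1$, or $2$ modulo eight. As an application, we obtain nontrivial homotopy groups of the space of positive scalar curvature metrics on $S^4$ in each of these degrees where torsion is found.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{Sma} and \cite{Hat}, Smale and Hatcher prove that the group $\Diff_\partial(D^n)$ of diffeomorphisms of the $n$-ball fixing a neighborhood of the boundary is contractible for $n=2$ and $n=3$. Since $\Diff(S^4)\simeq O(5)\times\DD$, the homotopy groups $\pi_k\DD$ measure the difference between the diffeomorphisms and the isometries of the four-sphere. The four-dimensional Smale conjecture is the assertion that they all vanish. Two methods have produced counterexamples:
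\begin{itemize}
\item Using configuration space integrals, Watanabe shows in \cite{Wat} that $\pi_k\DD\otimes\bbQ$ is nonzero whenever a certain vector space of trivalent graphs is nonzero. For $k\le 8$, this happens exactly when $k=1$, $4$, or $8$.
\item Using Seiberg--Witten theory, Kang, Park, and Taniguchi show in \cite{KPT} that $\pi_0\DD$ contains an element of order two. A different nontrivial element was announced earlier by Gabai, Gay, and Hartman in \cite{GGH}.
\end{itemize}
To our knowledge, it has remained open whether $\pi_2\DD\cong\pi_2\Diff(S^4)$ and $\pi_3\DD$ vanish. We show that neither does.

\begin{theorem}\label{main1}
The group $\pi_2\DD$ contains an element of order four.
\end{theorem}

\begin{theorem}\label{main2}
The group $\pi_3\DD$ has a $\bbZ/2$ summand, and $\pi_6\DD$ contains an element of order two.
\end{theorem}

Theorem \ref{main1} is part of a periodic pattern:

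\begin{theorem}\label{main3}
For every $j\ge0$, the groups $\pi_{8j}\DD$ and $\pi_{8j+1}\DD$ each have a $\bbZ/2$ summand, and $\pi_{8j+2}\DD$ contains an element of order four.
\end{theorem}

Consequently, $\pi_k\DD\neq0$ for every $k\le10$, with the possible exceptions of $k=5$ and $k=7$.

\begin{remark}
The statement about $\pi_0$ is the result of \cite{KPT}, and all of our elements are built from the diffeomorphism constructed there. It is the deck involution of a double cover of $S^4$ branched along a Cappell--Shaneson knot. Kang, Park, and Taniguchi use Miyazawa's degree \cite{Miy} to compute its $\Pin(2)$-equivariant families Bauer--Furuta invariant, in the sense of Lin and Mukherjee \cite{LM}. We quote this computation as Theorem \ref{kpt}.
\end{remark}

Our elements come from the fact that $B\DD$ is a four-fold loop space $\Omega^4Z$. A mapping class is an element of $\pi_5Z$, so it can be composed with homotopy classes of spheres and Moore spaces. Crowley and Schick \cite{CS}, and Crowley, Schick, and Steimle \cite{CSS}, use compositions and Toda brackets of this kind for balls of dimension at least six. They detect the results with Hitchin's index invariant \cite{Hit}, which they compute using smoothing theory. In dimension four, we instead prove a connected sum formula for families in which the summands may be permuted. The formula is then evaluated in equivariant stable cohomotopy for Theorems \ref{main1} and \ref{main3}, and against a Kervaire class for Theorem \ref{main2}.

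It is also shown in \cite{KPT} that the space $\mathcal R_+(S^4)$ of positive scalar curvature metrics has nontrivial $\pi_0$ and $\pi_1$, and nontrivial homotopy groups in infinitely many higher degrees. Our elements give an explicit list of such degrees, which includes two and three.

\begin{theorem}\label{main4}
Let $X$ be a smooth $\bbZ/2$-homology four-sphere, and fix a ball $D^4\subset X$. Each element of positive degree constructed in Theorems \ref{main1}--\ref{main3} keeps its order in $\pi_k\Diff(X)$ and vanishes in $\pi_k\operatorname{Homeo}(X)$. If $g_0\in\mathcal R_+(X)$, it also keeps its order in $\pi_k(\mathcal R_+(X),g_0)$ under the orbit map $h\mapsto h^*g_0$.
\end{theorem}

The paper is organized as follows. In Section 2, we set up the invariant and prove the connected sum formula. Section 3 contains the proofs of Theorems \ref{main1} and \ref{main3}, and Section 4 contains the proof of Theorem \ref{main2}. Section 5 treats homology spheres and positive scalar curvature.

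\section{The Bauer--Furuta invariant for disk bundles}

\subsection{Background on the families Bauer--Furuta invariant}
We begin with the form of the invariant that we will use; see \cite{BF, Bau, Szy, LM} for the general theory. Throughout, $T$ is a finite complex, which we replace by a homotopy equivalent compact manifold when smoothness is needed. The group $\G=\Pin(2)\subset\Sp(1)$ acts on quaternionic vector bundles by scalar multiplication.

\begin{definition}
A \emph{triple} over $T$ consists of two quaternionic vector bundles $V,W\to T$ of equal rank and a fiberwise based $\G$-map $\varphi:S^V\to S^W$. Triples are considered up to isomorphism, fiberwise $\G$-homotopy, and smashing with the identity map of a quaternionic bundle.
\end{definition}

Triples can be pulled back and smashed together. More generally, a finite covering $p:\widetilde T\to T$ and a triple $\Phi$ over $\widetilde T$ determine a \emph{norm} $N_p\Phi$ over $T$. Its fiber over $t$ is the smash product of the fibers of $\Phi$ over the points of $p^{-1}(t)$.

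Let $F=D+c$ be a $\G$-map between quaternionic Hilbert bundles over $T$, where $D$ is linear and Fredholm of index zero and $c$ is compact on bounded sets. Suppose that $F$ has no zeros on the boundary of a ball about the origin. If $W$ is a sufficiently large finite rank subbundle of the target and $V=D^{-1}(W)$, then $D+\operatorname{pr}_Wc$ has no zeros on the boundary of the ball in $V$, and so defines a triple. This triple is unchanged by homotopies with no zeros on the boundary, and by replacing the ball with another bounded invariant neighborhood of the same set of zeros. Direct sums of maps correspond to smash products of triples.

By a \emph{spin family}, we mean a bundle $E\to T$ with a fiberwise spin structure, whose fibers are finite disjoint unions of rational homology four-spheres. Choose fiberwise metrics. Since $b^+=0$, the operator $\Delta=d^+d^*$ on self-dual forms is invertible. The operator $P=d^*\Delta^{-1}$ then satisfies $d^+P=1$ and $d^*P=0$. Let $D$ be the spin Dirac operator, and let $q(\phi)$ be the imaginary self-dual form in the Seiberg--Witten equations, scaled so that $\langle q(\phi)\cdot\phi,\phi\rangle=|\phi|^4$. The map
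\begin{equation}\label{monopole}
F:L^2_5(S^+)\longrightarrow L^2_4(S^-),\qquad F(\phi)=D\phi+Pq(\phi)\cdot\phi
\end{equation}
has a compact zero set. We write $\Phi(E)$ for the resulting triple, which is independent of the metrics.

This is the usual families Bauer--Furuta invariant, with the isomorphism $d^+:\ker d^*\to\Omega^+$ cancelled. Indeed, substituting $a+Pq(\phi)$ for $a$ changes the monopole map $(d^+a-q(\phi),\,D\phi+a\cdot\phi)$ into $(d^+a,\,F(\phi)+a\cdot\phi)$. The last term can then be scaled to zero without changing the zero set.

\begin{lemma}\label{psc}
If $E$ admits a fiberwise metric of positive scalar curvature, then $\Phi(E)$ is the identity triple.
\end{lemma}

\begin{proof}
By the Weitzenb\"ock formula, $D\phi+\tau Pq(\phi)\cdot\phi$ vanishes only at $\phi=0$ for each $\tau\in[0,1]$. At $\tau=0$, this map is a linear isomorphism.
\end{proof}

\subsection{Connected sums}
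The connected sum formula for a single manifold is due to Bauer \cite{Bau}, and a formula for families is given by Tomlin in \cite{Tom}. We need to keep the $\G$-action and to allow the summands to be permuted, so we include a proof. It uses Bauer's method of cutting off the nonlinear terms and rotating pairs of necks.

\begin{proposition}\label{gluing}
Let $p:\widetilde T\to T$ be a finite covering, and let $E_0\to T$ and $E_1\to\widetilde T$ be spin families with connected fibers. Suppose that each $\tilde t\in\widetilde T$ specifies spin-framed four-balls in $(E_1)_{\tilde t}$ and in $(E_0)_{p(\tilde t)}$, varying continuously, and that the balls in each fiber of $E_0$ are disjoint. Let $E\to T$ be the fiberwise connected sum along these balls. Then
\[\Phi(E)=\Phi(E_0)\wedge N_p\Phi(E_1).\]
\end{proposition}

\begin{proof}
Call the complements of the balls the \emph{cores}. Give them metrics which are products with the unit three-sphere near the boundary. A \emph{cap} is a four-ball with a fixed metric of positive scalar curvature of the same form near the boundary, and a \emph{neck} is a copy of $[-3L,3L]\times S^3$.

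Let $Y$ be the family $E$ with a neck inserted at each connected sum, with the core of $E_0$ on the left. For each neck, we also add to $Y$ a disjoint sphere made from a second neck and two caps. Let $Y'$ be obtained by exchanging the right halves of the two necks in each pair. Lemma \ref{psc} gives $\Phi(Y)=\Phi(E)$, while $\Phi(Y')=\Phi(E_0)\wedge N_p\Phi(E_1)$. We will compare these triples for large $L$.

Write $\|\cdot\|_k$ for the $L^2_k$ norm. The fibers of $Y$ and $Y'$ have uniformly bounded geometry, so the constants in the Sobolev and elliptic estimates are independent of $L$ and of the fiber. Away from the cores, the scalar curvature $s$ is at least some $s_0>0$. Steps 1 and 2 apply to both $Y$ and $Y'$.

\smallskip
\emph{Step 1: the operators $\Delta^{-1}:L^2_k\to L^2_{k+2}$ are bounded uniformly in $L$.}
It is enough to bound the first eigenvalue of $\Delta$ from below. Otherwise, there is a sequence of eigenforms of unit $L^2$ norm, with $L\to\infty$ and eigenvalues tending to zero. We have $2\Delta=\nabla^*\nabla-2W^++s/3$, and the zeroth order term equals $2$ on the necks. Hence a definite portion of the $L^2$ norm lies on the cores and caps. A subsequence then converges to a nonzero $L^2$ harmonic two-form on a core or cap with cylindrical ends attached. By \cite[Proposition 4.9]{APS}, the space of such forms is the image of $H^2_c\to H^2$ with real coefficients. This image is zero, which is a contradiction.

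\smallskip
\emph{Step 2: cutting off the nonlinear term.}
Let $\rho$ be a function which equals one on the cores, falls to zero over the portion of length $L$ of each neck next to a core, and vanishes elsewhere. We obtain it by rescaling a fixed profile, so its derivatives are $O(1/L)$. For $\tau\in[0,1]$, put $\rho_\tau=1-\tau+\tau\rho$ and
\[F_\tau(\phi)=D\phi+\rho_\tau P(\rho_\tau q(\phi))\cdot\phi.\]
We claim that there are $M,\delta>0$ such that, for all large $L$ and all $\tau$,
\begin{equation}\label{apriori}
\|\phi\|_5\le2M\ \text{ and }\ \|F_\tau(\phi)\|_4\le\delta\quad\Longrightarrow\quad\|\phi\|_5\le M.
\end{equation}

Put $a=P(\rho_\tau q(\phi))$, $A=\rho_\tau a$, and $\psi=F_\tau(\phi)=D_A\phi$. Since $d^+A=\rho_\tau^2q(\phi)+(d\rho_\tau\wedge a)^+$, the Weitzenb\"ock formula gives
\begin{equation}\label{weitz}
\tfrac12d^*d|\phi|^2+\tfrac s4|\phi|^2+\rho_\tau^2|\phi|^4\le|D_A^*\psi|\,|\phi|+C|d\rho_\tau|\,|a|\,|\phi|^2.
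\end{equation}
For the moment let $M$ be arbitrary. If $\|\phi\|_5\le 2M$, then Step 1 gives $\|a\|_{C^0}\le CM^2$. The last term of (\ref{weitz}) is supported on the necks, and it is at most $s_0|\phi|^2/8$ once $L$ is large in terms of $M$. We also take $\delta\le1$ small enough, in terms of $M$, that $D_A^*\psi$ has $C^0$ and $L^2$ norms at most one. None of the bounds which follow depend on $M$.

At a maximum of $|\phi|$, inequality (\ref{weitz}) gives either $|\phi|^4\le C|\phi|^2+|\phi|$ or $s_0|\phi|^2/8\le|\phi|$, according to whether the point lies in a core. This bounds $\|\phi\|_{C^0}$. The cores have bounded volume, so integrating (\ref{weitz}) then bounds $\|\phi\|_0$. Step 1 now bounds $\|a\|_0$, and the interior elliptic estimate for $d^*+d^+$ bounds $\|a\|_{C^0}$. Finally, recall that
\[\|uv\|_k\le C\big(\|u\|_{C^0}\|v\|_k+\|u\|_k\|v\|_{C^0}\big).\]
For $k\le4$, a bound on $\|\phi\|_k$ therefore bounds $\|q(\phi)\|_k$, $\|a\|_k$, and $\|A\cdot\phi\|_k$ in turn. The equation $D\phi=\psi-A\cdot\phi$ then bounds $\|\phi\|_{k+1}$. Taking $M$ to be the resulting bound on $\|\phi\|_5$ proves (\ref{apriori}).

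When $\tau=0$ and $\psi=0$, the right side of (\ref{weitz}) vanishes, so every zero of $F_0$ has norm at most $M$. Thus $\Phi(Y)$ is the triple of $F_1$ on the ball of radius $3M/2$. The same holds for the corresponding map $F_1'$ on $Y'$.

\smallskip
\emph{Step 3: rotating the necks.}
Let $\vartheta$ be a function on $[-3L,3L]$ which rises from $0$ to $\pi/2$ over $[-L,L]$, again with a rescaled profile. In both $Y$ and $Y'$, order each pair of necks so that the first is attached to the core of $E_0$. Define a map $R$ from spinors or forms on $Y$ to those on $Y'$ by
\[R(u_1,u_2)=(u_1\cos\vartheta-u_2\sin\vartheta,\ u_1\sin\vartheta+u_2\cos\vartheta)\]
on each pair of necks. It extends by $-1$ over the right caps, and by the identity over the cores and left caps.

The map $R$ is $\G$-equivariant. It requires no ordering of $p^{-1}(t)$, so it is defined over all of $T$. The norms of $R^{\pm1}$ on $L^2_k$ are $1+O(1/L)$, and $R$ commutes with $D$, $d^*$, and $\Delta$ up to lower order operators with coefficients $O(1/L)$. By Step 1, the difference $RP-P'R$ has norm $O(1/L)$ on $L^2_5$. Moreover, $R$ is the identity on the support of $\rho$. It follows that
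\[\|F_1(\phi)-R^{-1}F_1'(R\phi)\|_4=O(1/L)\qquad\text{for }\|\phi\|_5\le2M.\]
By (\ref{apriori}), the linear homotopy between these two maps has no zeros of norm $3M/2$ when $L$ is large. The image under $R$ of the ball of radius $3M/2$ lies between the balls of radii $5M/4$ and $2M$, so it computes the triple of $F_1'$. Therefore $\Phi(Y)=\Phi(Y')$.
\end{proof}

From now on, write $B=B\DD$. A map $\xi:T\to B$ classifies a $D^4$-bundle which is trivialized near its boundary. Adding a trivial $D^4$-bundle gives an $S^4$-bundle with a preferred spin structure, and we denote its triple by $\Phi(\xi)$.

The operad of little four-disks acts on $B$ by inserting disk bundles into disjoint small disks in $D^4$. Since $B$ is connected, the recognition principle \cite{May} gives an equivalence $B\simeq\Omega^4Z$ compatible with this action. We identify $\pi_nB$ with $\pi_{n+4}Z$. Inserting disk bundles amounts to taking their connected sum with a trivial $S^4$-bundle. So if $\xi:\widetilde T\to B$ is inserted into a family of little disks indexed by a covering $p:\widetilde T\to T$, the resulting bundle $\xi'$ satisfies
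\begin{equation}\label{norm}
\Phi(\xi')=N_p\Phi(\xi).
\end{equation}
In particular, for the loop product on $B$ we have
\begin{equation}\label{product}
\Phi(\xi_1\cdot\xi_2)=\Phi(\xi_1)\wedge\Phi(\xi_2).
\end{equation}

\subsection{The invariant in stable cohomotopy}
Let $T$ be connected and based. Write $\widetilde\pi^0_\G(T)$ for its reduced $\G$-equivariant stable cohomotopy, where $\G$ acts trivially on $T$ and we stabilize by all representations. We set $\pi_n^\G=\widetilde\pi^0_\G(S^n)$, and write $\pi_n^s$ for the ordinary stable stems. Reduced classes are nilpotent, so $U(T)=1+\widetilde\pi^0_\G(T)$ is an abelian group under multiplication. The action of $\Sp(N)$ on $S^{\bbH^N}$ gives a natural homomorphism
\[J:[T,\Sp]\longrightarrow U(T).\]

The \emph{index} of $\xi:T\to B$ is the class of $V-W$ in $[T,B\Sp]$. If the index vanishes, a stable isomorphism $V\cong W$ turns $\Phi(\xi)$ into an element of $U(T)$. Its class
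\[w(\xi)\in U(T)/\operatorname{im}J\]
is independent of this choice. It is natural in $T$, and it is multiplicative by (\ref{product}).

For $n\ge1$, we identify $U(S^n)$ with the additive group $\pi_n^\G$. Recall that $\pi_n\Sp=0$ for $n\equiv0,1,2\pmod 8$, and that $\pi_n\Sp=\bbZ$ for $n\equiv3\pmod 8$. Writing $w=1+\Psi$, we obtain homomorphisms
\[\Psi:\pi_nB\to\pi_n^\G\quad(n\equiv1,2\bmod 8),\qquad\Psi:\pi_nB\to\pi_n^\G/J(\pi_n\Sp)\quad(n\equiv3\bmod 8).\]
By naturality, these commute with composition with the Hopf map $\eta$. The next lemma shows that no torsion is lost in the quotient.

\begin{lemma}\label{jinj}
For $n\equiv3\pmod 8$, the map $J:\pi_n\Sp\to\pi_n^\G$ is injective. Hence the torsion subgroup of $\pi_n^\G$ injects into $\pi_n^\G/J(\pi_n\Sp)$.
\end{lemma}

\begin{proof}
Let $V\to S^{n+1}$ be the bundle of quaternionic rank $N$ clutched by an element $\gamma$ of the kernel. For some representation $H$, there is a fiberwise $\G$-equivalence from $S^{V\oplus H}$ to the trivial bundle with fiber $S^{\bbH^N\oplus H}$. Restrict to $S^1\subset\G$, and split $H=H_0\oplus H_1$ into its fixed part and a complement.

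The equivalence preserves Thom classes in Borel cohomology up to sign, and so does its restriction to the fixed points. Restricting the Thom classes to the fixed points gives
\[e(V)e(H_1)=\pm u^{2N}e(H_1)\quad\text{in }H^*(S^{n+1};\bbQ)[u].\]
Here $e(H_1)$ is a nonzero multiple of a power of $u$, and $e(V)=\sum_ic_i(V)u^{2N-i}$. Thus $c_{(n+1)/2}(V)=0$, which forces $\gamma=0$.
\end{proof}

We can now state the input from \cite{KPT}. The group $\G$, with its left action and left invariant framing, represents a class $\alpha\in\pi_1^\G$. Equivalently, $\alpha=\tr(1)$, where $\tr:\pi_n^s\to\pi_{n+1}^\G$ is the transfer from the trivial subgroup. The tom Dieck splitting \cite[Chapter V]{LMS} exhibits the Thom spectrum $B\G^{\mathrm{ad}}$ as a summand of the $\G$-fixed points of the sphere spectrum. The class $\alpha$ is its bottom cell, which generates $\pi_1(B\G^{\mathrm{ad}})=\bbZ/2$. In particular, $\alpha$ is nonzero and has trivial $S^1$-fixed points. These two properties characterize the class called $\alpha$ in \cite[Section 2]{KPT}.

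\begin{theorem}[Kang--Park--Taniguchi]\label{kpt}
There is an element $f\in\pi_1B=\pi_0\DD$ of order two with $\Psi(f)=\alpha$.
\end{theorem}

Theorem 1.6 of \cite{KPT} and the computation following it give an orientation-preserving involution of the standard $S^4$ with this invariant, for either spin lift. We take $f$ to be its class under the isomorphism $\pi_0\DD\cong\pi_0\Diff^+(S^4)$.

\begin{lemma}\label{alpha}
The class $\alpha$ has the following properties.
\begin{enumerate}[(a)]
\item $\alpha^2=0$ in $\pi_2^\G$.
\item There is a transformation of cohomology theories $\kappa:\widetilde\pi^*_\G\to\widetilde\pi^*$, from equivariant to ordinary stable cohomotopy, with $\kappa(\alpha)=\eta$.
\item The Borel construction for the principal $\G$-bundle over a circle with holonomy $j\in\G$ sends $\alpha$ to the class in $\pi^0(S^1\times S^1)$ pulled back from $\eta^2\in\widetilde\pi^0(S^2)$.
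\end{enumerate}
\end{lemma}

\begin{proof}
The underlying framed manifold of $\G$ consists of two Lie-framed circles. So the nonequivariant class of $\alpha$ is $\operatorname{res}\alpha=2\eta=0$. Frobenius reciprocity gives $\alpha^2=\tr(\operatorname{res}\alpha)=0$.

The adjoint representation of $\G$ is the sign representation of $\G/S^1$. This gives a map from $B\G^{\mathrm{ad}}$ to the Thom spectrum of the sign representation over $B\bbZ/2$, which is $\Sigma^\infty\RP^\infty$. The map preserves bottom cells. Let $\kappa$ be the projection to the summand $B\G^{\mathrm{ad}}$, followed by this map and by the Kahn--Priddy map $\Sigma^\infty\RP^\infty\to S^0$ of \cite{KP}. The latter is $\eta$ on the bottom cell, which proves (b).

The class in (c) is represented by the total space of the bundle with its vertical framing. This total space is the torus $(\mathbb R\times S^1)/((t+2,z)\sim(t,-z))$. If the base is given its Lie framing, the resulting framing of the torus is translation invariant, so it represents $\eta^2$. The framing of the base does not affect the answer, because $\operatorname{res}\alpha=0$.
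\end{proof}

\section{The second homotopy group}

\subsection{Compositions defined on the two-sphere}
We first compute the invariant of $f\in\pi_5Z$ composed with any class which desuspends to $S^2$.

\begin{proposition}\label{james}
Let $\theta\in\pi_{n+1}(S^2)$, where $n\ge1$. Then $f\circ\Sigma^3\theta\in\pi_{n+4}Z=\pi_nB$ has index zero, and
\[w(f\circ\Sigma^3\theta)=1+\alpha\theta,\]
where $\theta$ also denotes its stable class in $\pi_{n-1}^s$.
\end{proposition}

\begin{proof}
Extend $f:S^1\to B$ to a loop map $\xi:\Omega S^2\to B$. Then $f\circ\Sigma^3\theta$ is the composite of $\xi$ with the adjoint $S^n\to\Omega S^2$ of $\theta$. The evaluation map $\Sigma\Omega S^2\to S^2$ defines a stable map $\Omega S^2\to S^1$. Let $u$ be the pullback of $\alpha$ along this map, so that $u$ pulls back to $\alpha\theta$ on $S^n$. It suffices to show that $\xi$ has index zero and that $w(\xi)=1+u$ on each stage $K_m$ of the James filtration of $\Omega S^2$ \cite{Jam}.

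Let $q_m:(S^1)^m\to K_m$ be the multiplication map, and let $c_r:(S^1)^r\to K_r/K_{r-1}=S^r$ be the collapse. Both $K_m$ and $(S^1)^m$ split as wedges of spheres after one suspension. Hence, in any cohomology theory, $q_m^*$ and $c_r^*$ are injective, and restriction from $K_m$ to $K_r$ is surjective for $r\le m$.

The map $\xi\circ q_m$ is the product of the $m$ pullbacks of $f$. Its index vanishes by (\ref{product}), so the index of $\xi|_{K_m}$ vanishes as well. Let $\alpha_i$ be the pullback of $\alpha$ from the $i$-th circle. By (\ref{product}) and Lemma \ref{alpha}(a),
\[q_m^*w(\xi)=\prod_{i=1}^m(1+\alpha_i)=1+\sum_{i=1}^m\alpha_i=q_m^*(1+u)\quad\text{modulo }\operatorname{im}J.\]
Choose $z\in U(K_m)$ representing $w(\xi)(1+u)^{-1}$. We know that $q_m^*z\in\operatorname{im}J$, and we must show that $z\in\operatorname{im}J$.

Suppose inductively that, after multiplying by an element of $\operatorname{im}J$, we have $z=1$ on $K_{r-1}$. Then $z|_{K_r}$ is pulled back from some $v\in U(S^r)$. Restricting $q_m^*z$ to $(S^1)^r$ shows that $c_r^*v=J(\gamma)$ for some $\gamma\in[(S^1)^r,\Sp]$.

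Let $e_i$ be the self-map of $(S^1)^r$ which sends the $i$-th coordinate to the basepoint. The operator $\Pi=\prod_i(1-e_i^*)$ acts on both of the abelian groups $[(S^1)^r,\Sp]$ and $U((S^1)^r)$, and it commutes with $J$. It fixes $c_r^*v$, since each $c_r\circ e_i$ is constant. In a cohomology theory, $\Pi$ is the projection onto the image of $c_r^*$. Thus $\Pi\gamma=c_r^*\gamma_0$ for some $\gamma_0\in\pi_r\Sp$. We get $c_r^*v=c_r^*J(\gamma_0)$, and hence $v=J(\gamma_0)$.

The pullback of $\gamma_0$ to $K_r$ extends to $K_m$. Dividing $z$ by the image of this extension under $J$ makes $z=1$ on $K_r$, which completes the induction.
\end{proof}

Let $M^{n+1}=S^n\cup_2e^{n+1}$ be the mod two Moore space, and let $i$ be the inclusion of its bottom cell. Recall that for $n\ge3$, the group $\pi_{n+2}(M^{n+1})$ is cyclic of order four, with a generator $\widetilde\eta$ satisfying $2\widetilde\eta=i\circ\eta^2$. Since $2f=0$, we may fix an extension $\bar f:M^6\to Z$ of $f$.

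\begin{proof}[Proof of Theorem \ref{main1}]
Consider $\bar f\circ\widetilde\eta\in\pi_7Z=\pi_3B=\pi_2\DD$. Its order divides four, and its double is $f\circ\eta^2$. The class $\eta^2$ is defined on $S^2$, so Proposition \ref{james} gives $\Psi(f\circ\eta^2)=\alpha\eta^2$. This is a torsion element of $\pi_3^\G$, and it is nonzero because $\kappa(\alpha\eta^2)=\eta^3\ne0$. By Lemma \ref{jinj}, it remains nonzero modulo $J(\pi_3\Sp)$. Therefore $f\circ\eta^2\ne0$.
\end{proof}

\subsection{Periodic families}
Let $d:\pi_n^s\to\pi_n\KO$ be induced by the unit map. We use two results of Adams \cite[Sections 7 and 12]{Ada}:
\begin{enumerate}[({A}1)]
\item A map $M^{n+9}\to M^{n+1}$ is a stable $K$-equivalence if its composite with the inclusion of the bottom cell and the collapse onto the top cell is the element of order two in $\pi_7^s$. It is then also a $\KO$-equivalence.
\item If $y\in\pi_{8j+1}^s$ and $d(y)\ne0$, then $y\eta^2\ne0$.
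\end{enumerate}
We also use the following two-primary groups from \cite{Tod}:
\[\pi_{12}(S^5)=\bbZ/2\{\sigma'''\},\qquad\pi_{13}(S^5)=\bbZ/2\{\varepsilon_5\},\qquad\pi_{14}(S^5)=(\bbZ/2)^3\{\nu_5^3,\ \mu_5,\ \eta_5\varepsilon_6\}.\]
All three inject into the stable stems, and the last maps onto $\pi_9^s$. The class $\sigma'''$ stabilizes to the element $8\sigma$ of order two. The classes $\mu_5$ and $\eta_5\varepsilon_6$ desuspend to $S^3$. Stably, both $d$ and multiplication by $\eta^2$ vanish on $\nu^3$ and $\eta\varepsilon$, and neither vanishes on $\mu$.

\begin{lemma}\label{adamsmap}
There is a map $A:M^{14}\to M^6$ which is a stable $\KO$-equivalence and satisfies
\[A\circ i\circ\eta^2=i\circ\Sigma^3\theta\]
for some $\theta\in\pi_{12}(S^2)$ whose stable class has $\eta\theta\ne0$.
\end{lemma}

\begin{proof}
The composites $2\iota_5\circ\sigma'''$, $\sigma'''\circ2\iota_{12}$, and $\sigma'''\circ\eta_{12}$ vanish, since they vanish stably. Let $\widetilde\sigma:S^{13}\to M^6$ be a coextension of $\sigma'''$. By \cite[Proposition 1.8]{Tod},
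\[2\widetilde\sigma\in i\circ\{2\iota_5,\sigma''',2\iota_{12}\}\qquad\text{and}\qquad\widetilde\sigma\circ\eta_{13}\in i\circ\{2\iota_5,\sigma''',\eta_{12}\}.\]
The first bracket lies in $\pi_{13}(S^5)$ and stabilizes into $\langle2,8\sigma,2\rangle=8\sigma\eta+2\pi_8^s=0$. So $2\widetilde\sigma=0$, and $\widetilde\sigma$ extends to a map $A:M^{14}\to M^6$. This is a $\KO$-equivalence by (A1).

The second bracket gives $A\circ i\circ\eta=i\circ m$ for some $m\in\pi_{14}(S^5)$. The class $i\circ\eta$ is nonzero in the $\KO$-homology of the Moore space, and $A$ is a $\KO$-equivalence, so $d(m)\ne0$. Hence $m$ is the sum of a multiple of $\nu_5^3$ and a class $\Sigma^2m_0$, where $m_0\in\pi_{12}(S^3)$ is either $\mu_3$ or $\mu_3+\eta_3\varepsilon_4$. Now $\nu_{11}\eta_{14}=0$, so the Barratt--Hilton formula \cite[Proposition 3.1]{Tod} gives
\[m\circ\eta_{14}=\Sigma^2m_0\circ\eta_{14}=\eta_5\circ\Sigma^3m_0=\Sigma^3(\eta_2\circ m_0).\]
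Take $\theta=\eta_2\circ m_0$. Stably, $\eta\theta=\eta^2\mu\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
For $j=0$, the classes $f$ and $f\circ\eta$ are killed by two, and $\kappa\Psi$ sends them to $\eta$ and $\eta^2$. Thus $d\kappa\Psi$ splits off a $\bbZ/2$ summand in each case. The element of order four is given by Theorem \ref{main1}.

Let $\bar\beta_1:M^{10}\to B$ be the adjoint of $\bar f\circ A:M^{14}\to Z$. For $j\ge1$, define
\[\bar\beta_{j+1}=\bar\beta_j\circ\Sigma^{8j-4}A:M^{8j+10}\longrightarrow B,\qquad\beta_j=\bar\beta_j\circ i\in\pi_{8j+1}B.\]
Each $\beta_j$ satisfies $2\beta_j=0$. We claim that $d\kappa\Psi(\beta_j)\ne0$.

By Lemma \ref{adamsmap}, we have $\beta_1\circ\eta^2=f\circ\Sigma^3\theta$. Proposition \ref{james} then gives $\Psi(\beta_1)\eta^2=\alpha\theta$ modulo $J(\pi_{11}\Sp)$. Both sides are torsion, so they are equal by Lemma \ref{jinj}. Applying $\kappa$, we find that $\kappa\Psi(\beta_1)\eta^2=\eta\theta\ne0$. The description of $\pi_9^s$ above now proves the claim for $j=1$.

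The groups $[M^{8j+2},B\Sp]$ and $[M^{8j+2},\Sp]$ both vanish. Therefore $w(\bar\beta_j)=1+y_j$ for a well-defined class $y_j\in\widetilde\pi^0_\G(M^{8j+2})$, and naturality gives $y_{j+1}=A^*y_j$. Consider the image of $\kappa(y_j)$ in $\widetilde{\KO}{}^0(M^{8j+2})\cong\bbZ/4$. An element of this group is a generator exactly when it is nonzero on the bottom cell. We have shown that the image is a generator for $j=1$. Since $A$ is a $\KO$-equivalence, it is a generator for every $j$. This proves the claim.

It follows that $d\kappa\Psi$ is nonzero on both $\beta_j$ and $\beta_j\circ\eta$. These classes therefore generate $\bbZ/2$ summands of $\pi_{8j+1}B$ and $\pi_{8j+2}B$. Finally, the order of $\bar\beta_j\circ\widetilde\eta\in\pi_{8j+3}B$ divides four, and its double is $\beta_j\circ\eta^2$. The class $\Psi(\beta_j)\eta^2$ is torsion, and its image under $\kappa$ is nonzero by (A2). Lemma \ref{jinj} gives $\Psi(\beta_j\circ\eta^2)\ne0$.
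\end{proof}

\section{The third homotopy group}

\subsection{Background on the Kervaire classes}
The Hopf map $\nu$ does not desuspend to $S^2$, so Proposition \ref{james} does not apply to $f\circ\nu$. We will detect this class using (\ref{norm}) for a nontrivial double covering. In this section, homology and cohomology have $\bbZ/2$ coefficients.

The space $G/O$ classifies stable fiber homotopy equivalences $S^V\to S^W$ between real vector bundles. Over a closed manifold, the transverse preimage of the zero section of $W$ is the associated degree one normal map. We need the following facts; see \cite{RS, BMM, MM}.
\begin{enumerate}[({K}1)]
\item There are classes $k_2,k_6\in H^*(G/O)$ which are primitive for the Whitney sum. For a closed six-manifold $Y$, possibly nonorientable, the normal map classified by $g:Y\to G/O$ has Kervaire invariant
\[\langle g^*k_6+v_2(Y)^2\,g^*k_2,[Y]\rangle,\]
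where $v_2$ is the Wu class. The Kervaire invariant is the Arf invariant of a nonsingular quadratic form on the kernel of the normal map in $H_3$.
\item The groups $\pi_n(G/O)$ for $n=1,\ldots,6$ are $0,\bbZ/2,0,\bbZ,0,\bbZ/2$. The generators in degrees two and six are the images of $\eta^2$ and $\nu^2$, and are detected by $k_2$ and $k_6$. The image of $\nu^3$ in $\pi_9(G/O)=(\bbZ/2)^2$ is nonzero.
\end{enumerate}

Let $p:\widetilde Y\to Y$ be a double covering, classified by $t\in H^1(Y)$. Smashing over the fibers of $p$ takes a map $g:\widetilde Y\to G/O$ to a map $N_pg:Y\to G/O$. In cohomology, we have the transfer $p_!$ and the Evens norm $N_p:H^k(\widetilde Y)\to H^{2k}(Y)$. The latter is multiplicative, and it satisfies $N_p(p^*v)=v^2+tv$ for $v\in H^1(Y)$.

The next lemma computes a Dyer--Lashof operation in $G/O$. These operations were determined by Madsen \cite{Mad}; we give a direct proof of the formula that we need.

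\begin{lemma}\label{kervaire}
For any $g:\widetilde Y\to G/O$, we have $(N_pg)^*k_6=p_!(g^*k_6)+t^2N_p(g^*k_2)$.
\end{lemma}

\begin{proof}
Consider the universal case, in which $Y=S^\infty\times_{\bbZ/2}(G/O)^2$ and $g$ is the projection to the first copy of $G/O$. Since $k_6$ is primitive, the class $(N_pg)^*k_6+p_!(g^*k_6)$ pulls back to zero on $\widetilde Y$. By Steenrod's calculation of the cohomology of an extended square, the kernel of $p^*$ is spanned by the classes $t^iN_p(g^*a)$ with $i\ge1$ and $a\in H^*(G/O)$. In degree six, these are $t^6$ and $t^2N_p(g^*k_2)$. Restricting to the basepoint of $G/O$ shows that $t^6$ does not occur. So there is a universal constant $\lambda\in\bbZ/2$ with
\[(N_pg)^*k_6=p_!(g^*k_6)+\lambda\,t^2N_p(g^*k_2).\]

To find $\lambda$, take $Y=S^2\times_{\bbZ/2}(S^2\times S^2)$, where the involution is antipodal on the first factor and exchanges the other two. Let $g$ be the projection to the second factor, followed by the generator of $\pi_2(G/O)$. This generator classifies the normal map $T^2\to S^2$, where $T^2$ is the Lie-framed torus. Hence $N_pg$ classifies the normal map
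\begin{equation}\label{normalmap}
S^2\times_{\bbZ/2}(T^2\times T^2)\longrightarrow S^2\times_{\bbZ/2}(S^2\times S^2).
\end{equation}
The tangent bundle of $Y$ is stably pulled back from $\RP^2$, so $v_2(Y)^2=0$. Also, $g^*k_6=0$, and $t^2N_p(g^*k_2)$ is the top class of $Y$. By (K1), the Kervaire invariant of (\ref{normalmap}) is $\lambda$.

A linear automorphism of $T^2$ of order three preserves the framing and the map to $S^2$ up to homotopy. It therefore acts on the middle dimensional kernel $\mathcal K$ of (\ref{normalmap}), preserving the quadratic form. For any space $X$, we have
\[H_*(S^2\times_{\bbZ/2}X^2)\cong H_*\big(C_*(S^2)\otimes_{\bbZ/2}H_*(X)^{\otimes2}\big).\]
Put $H=H_1(T^2)$. The mixed terms $H\otimes H_*(S^2)$ and $H_*(S^2)\otimes H$ together contribute $H\otimes H_2(S^2\times S^2)$ to $\mathcal K$. The term $H\otimes H$ contributes the twisted homology group $H_1(\RP^2;H\otimes H)$, which is isomorphic to $H$ by $a\mapsto[\RP^1]\otimes a\otimes a$. Thus $\mathcal K$ has dimension six, and $\bbZ/3$ acts freely on its nonzero vectors.

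It follows that the number of zeros of the quadratic form is $1$ modulo $3$. A nonsingular form of rank six has $36$ zeros if its Arf invariant is zero, and $28$ if its Arf invariant is one. We conclude that $\lambda=1$.
\end{proof}

\subsection{A characteristic class for disk bundles}
Let $\xi:T\to B$. On each fiber, $\Phi(\xi)$ has degree one by Lemma \ref{psc}. Apply the Borel construction for the principal $\G$-bundle $\Sp(1)\to\Sp(1)/\G=\RP^2$. The result is a fiber homotopy equivalence between real vector bundles over $T\times\RP^2$, which is classified by a map
\[g(\xi):T\times\RP^2\longrightarrow G/O.\]
No trivialization of the index is needed here. The construction takes smash products to Whitney sums, and it commutes with norms.

\begin{definition}
For $\xi:T\to B$, define $\chi(\xi)\in H^4(T)$ to be the slant product $g(\xi)^*k_6/[\RP^2]$.
\end{definition}

This class is natural, so it defines a homomorphism $\chi:H_4(B)\to\bbZ/2$. By (\ref{product}) and the primitivity of $k_6$, we have $\chi(\xi_1\cdot\xi_2)=\chi(\xi_1)+\chi(\xi_2)$. Hence $\chi$ vanishes on Pontryagin products of classes of positive degree.

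\begin{proposition}\label{nu}
The homomorphism $\chi$ is nonzero on the Hurewicz image of $f\circ\nu_5\in\pi_8Z=\pi_4B$.
\end{proposition}

\begin{proof}
Let $x$ generate $H_1(\Omega^4S^5)$. By \cite[Part III]{CLM}, the group $H_4(\Omega^4S^5)$ has basis $x^4$, $x\cdot Q_1x$, and $Q_2x$. The class $Q_2x$ is represented by
\[Q=S^2\times_{\bbZ/2}(S^1\times S^1),\]
where $S^2$ parametrizes pairs of antipodal little disks.

Since $\nu_5$ is the suspension of a class of Hopf invariant one, its adjoint in $\pi_6(\Omega^2S^5)$ has nonzero Hurewicz image, namely the square of the generator of $H_3$. This is the double homology suspension of the Hurewicz image of its adjoint in $\pi_4(\Omega^4S^5)$. Homology suspension kills products, so the latter image is $Q_2x$ modulo products. It therefore suffices to evaluate $\chi$ on the bundle $\xi'$ over $Q$ obtained by inserting a copy of $f$ into each of the two disks.

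Let $s\in H^1(S^1)$ and $v\in H^1(\RP^2)$ be the generators. The map $g(f):S^1\times\RP^2\to G/O$ is nullhomotopic on $\mathrm{pt}\times\RP^2$. By Theorem \ref{kpt} and Lemma \ref{alpha}(c), its restriction to $S^1\times\RP^1$ is pulled back from the generator of $\pi_2(G/O)$. Hence
\[g(f)^*k_2=sv\qquad\text{and}\qquad g(f)^*k_6=0,\]
the second equation holding for dimension reasons.

Let $p$ be the double covering $S^2\times S^1\times S^1\times\RP^2\to Q\times\RP^2$. By (\ref{norm}), the map $g(\xi')$ is the norm of the pullback of $g(f)$ from the first circle and $\RP^2$. Since $t^3=0$ on $Q$, Lemma \ref{kervaire} gives
\[g(\xi')^*k_6=t^2N_p(sv)=t^2N_p(s)(v^2+tv)=t^2N_p(s)\,v^2.\]
The class $N_p(s)$ restricts to the top class of the fiber of $Q\to\RP^2$, so $t^2N_p(s)$ is the top class of $Q$. Therefore $\langle\chi(\xi'),[Q]\rangle=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
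Let $\beta=f\circ\nu_5\in\pi_4B=\pi_3\DD$. Since $\nu_5$ is a suspension and $2f=0$, we have $2\beta=0$. By Proposition \ref{nu}, $\beta$ generates a $\bbZ/2$ summand.

Next, consider $g(\beta):S^4\times\RP^2\to G/O$. It is nullhomotopic on $\mathrm{pt}\times\RP^2$. It is also nullhomotopic on $S^4\times\mathrm{pt}$, since $2\beta=0$ and $\pi_4(G/O)=\bbZ$. So it factors through $S^4\wedge\RP^2=M^6$. Since $\pi_5(G/O)=0$, it factors further through the top cell $S^6$. By Proposition \ref{nu} and (K2), the resulting element of $\pi_6(G/O)$ is the image of $\nu^2$.

The class $\beta\circ\nu_4\in\pi_7B=\pi_6\DD$ equals $f\circ\nu_5^2$, so it is killed by two. By naturality, $g(\beta\circ\nu_4)$ is the collapse $S^7\times\RP^2\to S^9$ followed by the image of $\nu^3$. Both of the maps
\[\pi_9(G/O)/2\longrightarrow[S^7\wedge\RP^2,G/O]\longrightarrow[S^7\times\RP^2,G/O]\]
are injective. It follows from (K2) that $g(\beta\circ\nu_4)$ is essential, and so $\beta\circ\nu_4\ne0$.
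\end{proof}

\section{Homology spheres and positive scalar curvature}
Both of our invariants depend only on the closed spin family, and both vanish in the presence of positive scalar curvature. This allows us to transfer the elements to other spaces.

\begin{proof}[Proof of Theorem \ref{main4}]
The group of homeomorphisms of $D^4$ fixing the boundary is contractible by the Alexander trick. So all of the elements vanish in $\pi_k\operatorname{Homeo}(X)$.

Let $\beta\in\pi_{k+1}B$, with $k\ge1$, be one of the elements of order two, or twice one of the elements of order four. In each case, we showed that $\Psi(\beta)$ or $g(\beta)$ is nontrivial. Let $E\to S^{k+1}$ be the $X$-bundle obtained by inserting $\beta$ into $D^4\subset X$. It has a unique fiberwise spin structure, and Proposition \ref{gluing} gives
\[\Phi(E)=\Phi(X)\wedge\Phi(\beta).\]
The map $\Phi(X)$ is $\G$-stably homotopic to the identity by \cite[Lemma 2.1]{KPT}. Hence the invariants $\Psi$ and $g$ formed from $\Phi(E)$ agree with those of $\beta$, while those of the trivial $X$-bundle vanish. Thus $E$ is nontrivial, and $\beta$ is nonzero in $\pi_k\Diff(X)$.

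If the image of $\beta$ in $\pi_k(\mathcal R_+(X),g_0)$ were zero, a nullhomotopy would give $E$ a fiberwise metric of positive scalar curvature. This would contradict Lemma \ref{psc}.
\end{proof}

Several questions remain. We have not decided whether $\pi_5\DD$ and $\pi_7\DD$ vanish, and we do not know if $\pi_k\DD$ is nonzero for every $k$. All of the elements constructed here have finite order, so it would be interesting to know whether $\pi_2\DD$ is infinite. Our arguments also use the vanishing of $b_2$, and they do not determine the images of these elements in $\pi_k\Diff(\mathbb{CP}^2)$ or $\pi_k\Diff(S^2\times S^2)$.

\end{document}
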